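\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthms}{Theorem}
\renewcommand{\themainthms}{\Alph{mainthms}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Spc}{\underline{\mathrm{Spc}}}
\newcommand{\GF}{\underline{\mathrm{GF}}}
\newcommand{\GP}{\underline{\mathrm{GP}}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exal}{Exal}
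\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bl}{Bl}
\title{A valuative criterion for algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a moduli problem of smooth proper algebraic spaces is an algebraic stack if and only if its one-parameter formal deformations are algebraizable. No polarization is assumed, and the characteristic is arbitrary. The main step is to show that the algebraizable locus of a smooth formal family is a countable union of closed subschemes. In a versal family, each of these comes from an algebraic family. We also construct a Hilbert stack of generically finite maps, and deduce that the simultaneous resolutions of a proper family form an algebraic space in every dimension.
\end{abstract}
\maketitle

\section*{Introduction}
M.~Artin's criterion for algebraicity \cite{Ar74} has two deep hypotheses: openness of versality and effectivity. J.~Hall's form of the criterion \cite[Thm.~A]{Hall} reduces the first to the coherence of some functors, and for moduli of varieties this is automatic. The second is different. It can fail, as it does for K3 surfaces. It is usually secured by adding an ample line bundle, which changes the moduli problem and excludes non-projective varieties. In this paper we study effectivity without polarizations.

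Let $\Spc$ be the stack of flat, proper, finitely presented families of algebraic spaces over a base scheme $S$. A \emph{moduli problem} is an \'etale stack $M$ with a $1$-morphism $M\to\Spc$ that is representable by algebraic stacks locally of finite presentation. Thus $M$ parameterizes spaces satisfying an open condition, say, or carrying sheaves, subspaces or maps. We call $M$ a moduli problem \emph{of smooth spaces} if its image consists of smooth families. For these, the whole of Artin's criterion collapses to one condition on discrete valuation rings.

\begin{mainthms}\label{A}
Fix an excellent scheme $S$ and a moduli problem $M$ of smooth spaces over $S$. Let $V$ range over the complete discrete valuation rings over $S$ with algebraically closed residue field. The following are equivalent.
\begin{enumerate}
\item \emph{[Algebraicity]} $M$ is an algebraic stack, locally of finite presentation over $S$.
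\item \emph{[Effectivity on arcs]} Each functor $M(V)\to\varprojlim_n M(V/\fm_V^n)$ is essentially surjective.
\item \emph{[Moishezon condition]} For each object of $\varprojlim_n M(V/\fm_V^n)$, every connected component of the underlying formal space, of relative dimension $d$, has a line bundle with $d+1$ sections that are algebraically independent over $V$.
\end{enumerate}
\end{mainthms}

This is not a consequence of Artin's other axioms (Example \ref{ex}). It comes from a description of the locus along which a formal family is algebraizable.

\begin{mainthms}\label{B}
Fix a complete noetherian local ring $A$ and a smooth proper formal algebraic space $\fX$ over $A$. There is a countable set of pairwise incomparable primes $\fp_j\subset A$ with the following property. For every local homomorphism $A\to B$ of complete noetherian local rings,
\[
\fX_B \text{ is algebraizable}\iff \spec B\to\spec A\text{ has image in }\textstyle\bigcup_j V(\fp_j).
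\]
In particular, if $A\to B$ is injective and $\fX_B$ is algebraizable, then so is $\fX$.
\end{mainthms}

No flatness or finiteness is asked of $A\to B$. For a versal family, the loci $V(\fp_j)$ are themselves algebraic. This gives a form of Artin's algebraization theorem with no effectivity hypothesis.

\begin{mainthms}\label{C}
Fix an excellent scheme $S$, a field $k$ of finite type over $S$, and a smooth proper algebraic $k$-space $X_0$. Let $\fX$ be a versal formal deformation of $X_0$ over a complete noetherian local $S$-algebra $R$ with residue field $k$. Let $\fp_j\subset R$ be the primes of Theorem \ref{B}. For each $j$ there are a finite type $S$-scheme $T_j$, a point $t_j\in T_j$, a smooth proper family $X_j\to T_j$, and an $S$-isomorphism $\widehat{\Orb}_{T_j,t_j}\cong R/\fp_j$ identifying the completion of $X_j$ with $\fX_{R/\fp_j}$.
\end{mainthms}

So the algebraic deformations of any smooth proper variety are arranged like those of a K3 surface. They fill out countably many algebraic germs in one formal deformation space.

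Our last result allows arbitrary singularities. Fix a separated algebraic space $X$, locally of finite type over $S$. Let $\GF_X$ be the stack of pairs $(Z,f)$, where $Z\in\Spc(T)$ and $f\colon Z\to X_T$ is quasi-finite at every associated point of every fiber of $Z\to T$. Let $\GP_X$ be the stack of triples $(Z,f,L)$, where $f\colon Z\to X_T$ is a morphism and $L$ is a line bundle on $Z$ that is ample on $f^{-1}(f(z))$ for every such associated point $z$.

\begin{mainthms}\label{D}
If $S$ is excellent, then $\GF_X$ and $\GP_X$ are algebraic stacks, locally of finite presentation over $S$.
\end{mainthms}

It follows that the simultaneous resolutions of a proper flat family with geometrically reduced fibers, of any dimension, form an algebraic space (Corollary \ref{res}).

\subsection*{Relation with other work}
The basic algebraization theorem is A.~Grothendieck's, for formal schemes with an ample line bundle \cite[III.5.4.5]{EGA}. M.~McQuillan recently proved a flattening theorem for formal spaces \cite[Thm.~1.2]{McQ}. He also showed that algebraizability depends only on the reduction, and he replaced ampleness by a nefness condition together with a condition on the special fiber \cite[Thm.~1.4]{McQ}. His flattening theorem is essential here. In \S\ref{s:mod} we combine it with Artin's contraction theorem, following the plan of Artin's proof that Moishezon spaces are algebraic \cite[\S7]{Ar70}. For related results in rigid geometry, see B.~Conrad \cite{Con} and P.~Achinger and A.~Youcis \cite{AY}. The main contributions of this paper begin in \S\ref{s:loci}.

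The loci of Theorem \ref{B} are familiar for K3 surfaces \cite{Del}. For smooth families of compact complex manifolds there are analogous results on the set of Moishezon fibers; see \cite{RT,Kol22}. They rely on cycle spaces or on the exponential sequence. Our argument is a dimension count on the formal Picard space. It applies in positive and mixed characteristic, where that space need not be flat.

That $\Spc$ satisfies Artin's axioms other than effectivity is known \cite[0D1D]{Stacks}; see also J.~Starr \cite{Starr}. The quasi-finite locus of $\GF_X$ is the Hilbert stack, which is algebraic by \cite{Lie} and \cite[Thm.~9.1]{Hall}. Those works allow $X$ to be a stack, and \cite{HR} allows it to be non-separated. In all of them the source is quasi-finite over $X$. The stack $\GP_S$ is the usual stack of polarized schemes. Artin proved that the functor of simultaneous resolutions is representable for families of surfaces with isolated singularities \cite{ArRes}; his families need not be proper, while ours are.

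We do not treat singular families in Theorems \ref{A}--\ref{C}. Nor do we settle J.~Koll\'ar's expectation that small deformations of a non-projective variety of general type are again of general type \cite{Kol21}.

\subsection*{Outline}
In \S\ref{s:formal} we collect facts on formal spaces, and in \S\ref{s:mod} we prove the algebraization criteria that we need. Theorem \ref{B} is proved in \S\ref{s:loci} and Theorem \ref{A} in \S\ref{s:proof}. Theorems \ref{C} and \ref{D} are the subjects of \S\ref{s:app1} and \S\ref{s:app2}.

\subsection*{Assumptions, conventions, and notations}
A \emph{complete ring} is a complete noetherian local ring, and homomorphisms of complete rings are local. For a complete ring $(A,\fm)$ we put $A_n=A/\fm^{n+1}$, and $A\langle y_1,\dots,y_g\rangle$ is the $\fm$-adic completion of the polynomial ring.

An \emph{arc} of $A$ is a homomorphism to a complete discrete valuation ring $V$ with algebraically closed residue field. Every complete domain has an injective arc \cite[II.7.1.7, $0_{\mathrm{III}}$.10.3.1]{EGA}. Let $A\subset A'$ be a finite extension of complete domains. An injective arc $A\to V$ extends to an injective arc of $A'$ after a finite extension of $V$: normalize $V$ in a residue field of $A'\otimes_A\operatorname{Frac}V$.

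Sections $s_0,\dots,s_d$ of a line bundle are \emph{algebraically independent over $A$} if no nonzero homogeneous polynomial over $A$ vanishes on them. For homogeneity, the functors $\Exal$, and coherent and finitely generated functors, we follow \cite{Hall}.

\section{Formal spaces}\label{s:formal}
Fix a complete ring $(A,\fm,k)$. A \emph{formal space} $\fX$ over $A$ is a sequence of proper algebraic $A_n$-spaces $X_n$ with isomorphisms $X_n\cong X_{n+1}\otimes A_n$. It is \emph{flat} or \emph{smooth} if every $X_n$ is. It is \emph{algebraizable} if it is the completion $\widehat X$ of a proper algebraic $A$-space.

An affine \'etale scheme over $X_0$ lifts uniquely to \'etale maps $\spec C_n\to X_n$, and we call $C=\varprojlim C_n$ a \emph{chart}. All ideals of $\Orb_\fX$ will be coherent. The \emph{image} of a morphism $f\colon\fY\to\fX$ is the closed subspace defined by the kernel of $\Orb_\fX\to f_*\Orb_\fY$. We call $f$ \emph{dominant} if this kernel is zero, and \emph{surjective} if it is nilpotent. The blow-up $\Bl_J\fX$ of an ideal $J$ is obtained by completing the blow-ups of the charts.

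We use the following standard facts \cite[III.3.4, III.5]{EGA}, \cite[Ch.~V]{Knu}.
\begin{enumerate}
\item[(F1)] Coherent sheaves on $\fX$ satisfy the ascending chain condition and have coherent direct images. If $\fX$ is flat and $L$ is a line bundle, there is a complex $K^0\to K^1\to\cdots$ of finite free $A$-modules such that $K^\bullet\otimes_AB$ computes the cohomology of $L$ on $\fX_B$ for every complete $B$.
\item[(F2)] If $Y$ is separated and locally of finite type over $A$, then completion is an equivalence on coherent sheaves with proper support. Hence completion is fully faithful on proper $A$-spaces. The image of a morphism $\fX\to\widehat Y$ is algebraizable, and so is $\fX$ if the morphism is finite. Blow-ups of algebraizable formal spaces are algebraizable.
\end{enumerate}

Define $\dim\fX$ to be the largest dimension of a chart, so that $\dim\widehat X=\dim X$. We call $\fX$ \emph{integral} if it is nonempty and a product of nonzero ideals is nonzero. The image of an integral formal space is integral.

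\begin{lem}\label{integral}
Fix an integral formal space $\fX$ of dimension $D$ and a nonzero ideal $J$. Let $\pi\colon\fX'=\Bl_J\fX\to\fX$.
\begin{enumerate}
\item The charts of $\fX$ are reduced, and their local rings at closed points have dimension $D$. Moreover, $\dim V(J)<D$.
\item The morphism $\pi$ is dominant, and $\pi^{-1}V(J)\to V(J)$ is surjective.
\item Every nonzero ideal of $\fX'$ contains the extension of a nonzero ideal of $\fX$. The space $\fX'$ is integral of dimension $D$.
\end{enumerate}
\end{lem}
\begin{proof}
A chart $C$ is excellent \cite{KS}. It is a quotient of $\Lambda\langle x_1,\dots,x_r\rangle$ with $\Lambda$ complete and regular, and all maximal ideals of that regular ring have the same height. So for each prime $\fq\subset C$, all maximal ideals of $C/\fq$ have the same height.

A morphism of charts induces finite \'etale maps of completed local rings at closed points. Hence the nilradicals of the charts glue to an ideal of $\Orb_\fX$. So do the ideals of sections whose support has dimension less than $D$. Both ideals have nonzero annihilator, so both vanish. The annihilator of $J$ is zero, so $J$ contains a nonzerodivisor on each chart. This proves (1). It also shows that the blow-up of each chart is surjective and schematically dominant, which gives (2).

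Let $I'$ be a nonzero ideal of $\fX'$. For $m\gg0$ we have $\pi_*(J^m\Orb_{\fX'})=J^m$, and $J^mI'$ is generated by $I=\pi_*(J^mI')$. Then $I$ is a nonzero ideal of $\fX$ with $I\Orb_{\fX'}\subset I'$. By (2), it follows that $\fX'$ is integral. Its dimension is $D$ by the dimension formula.
\end{proof}

The next result is the case of McQuillan's theorem that we need. His consistency hypothesis holds because our special fibers are excellent \cite[Rem.~1.1]{McQ}.

\begin{thm}[{\cite[Thm.~1.2]{McQ}}]\label{flatten}
Fix a dominant morphism $\fY\to\fX$ of integral formal spaces. There is a finite sequence $\fX'\to\fX$ of blow-ups of nonzero ideals such that the strict transform $\fY'\subset\fY\times_\fX\fX'$ is flat over $\fX'$.
\end{thm}

By Lemma \ref{integral}, $\fY'$ is obtained from $\fY$ by blow-ups of nonzero ideals, and $\fY'\to\fX'$ is dominant. By flatness, its fibers over closed points have dimension $\dim\fY-\dim\fX$.

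The nilpotent case of the following lemma is also in \cite{McQ}.

\begin{lem}\label{glue}
Fix a formal space $\fX$ and ideals $I_1,\dots,I_r$ whose product is nilpotent. If each $V(I_j)$ is algebraizable, then so is $\fX$.
\end{lem}
\begin{proof}
By induction it suffices to treat two cases.

Suppose that $r=2$ and $I_1\cap I_2=0$. Glue the algebraizations of $V(I_1)$ and $V(I_2)$ along that of $V(I_1+I_2)$; such pushouts exist in algebraic spaces \cite{TT}. This gives a proper $A$-space $X$. Let $P_n$ be the pushout of the $n$th truncations of these three spaces. It is the closed subspace of $\fX$ defined by $(I_1+\fm^{n+1}\Orb)\cap(I_2+\fm^{n+1}\Orb)$, and similarly for $X$. By the Artin--Rees lemma, both $\fX$ and $\widehat X$ are the colimit of the $P_n$.

Suppose that $r=1$ and $I=I_1$ has square zero. Write $V(I)=\widehat Y$ and $I=\widehat N$, with $N$ coherent on $Y$. Put $N_n=I/(I\cap\fm^{n+1}\Orb_\fX)$. By Artin--Rees, $(N_n)$ is pro-isomorphic to $(N/\fm^{n+1}N)$. The space $X_n$ is a square zero extension of $Y\otimes A_n$ by $N_n$. Pushing out along $Y\otimes A_n\to Y$ \cite[Prop.~A.2]{Hall} gives compatible extensions $Y^{(n)}$ of $Y$ by $N_n$, with $Y^{(n)}\otimes A_n=X_n$.

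The theorem on formal functions gives
\[
\Ext^1(L_{Y/A},N)=\varprojlim_n\Ext^1(L_{Y/A},N_n).
\]
So there is an extension $X$ of $Y$ by $N$ that induces every $Y^{(n)}$. The isomorphisms can be chosen compatibly, because the modules $\Ext^0(L_{Y/A},N_n)$ have finite length. For $l\gg n$ we obtain $X\otimes A_n=Y^{(l)}\otimes A_n=X_n$. Thus $\widehat X\cong\fX$.
\end{proof}

\section{Modifications}\label{s:mod}
We recall Artin's contraction theorem \cite[Thm.~3.1]{Ar70}, in the generality of \cite[0GH7, 0GIB]{Stacks}. Let $Z$ be an algebraic space of finite type over an excellent ring, and let $E\subset Z$ be closed. Let $g\colon Z_{/E}\to W$ be a formal modification, where $W$ is a noetherian formal algebraic space with $W_{\mathrm{red}}$ of finite type. Then there are a space $X$ locally of finite type, a closed subset $T\subset X$, and a proper morphism $Z\to X$ under which $E$ is the preimage of $T$, which is an isomorphism over $X\setminus T$, and whose completion along $T$ is $g$. These data are unique up to unique isomorphism.

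Conversely, the completion of such a morphism of noetherian spaces is a formal modification, and the notion is \'etale local on $W$. In particular, the blow-up of an ideal of definition of $W$ is a formal modification.

\begin{thm}\label{moishezon}
Fix a formal space $\fX$ over a complete ring $A$. Then $\fX$ is algebraizable in each of the following cases.
\begin{enumerate}
\item There are a proper $A$-space $Y$ and a surjective morphism $\widehat Y\to\fX$.
\item $\fX$ is integral, and there are a proper $A$-space $H$ with $\dim H\geq\dim\fX$ and a dominant morphism $\fX\to\widehat H$.
\end{enumerate}
\end{thm}
\begin{proof}
We argue by induction on $D=\dim\fX$, starting from the empty space.

\emph{Step 1. If $\fX$ is integral, $J\neq0$ and $\Bl_J\fX=\widehat Z$, then $\fX$ is algebraizable.}
Put $\fW_m=V(J^{m+1})$, and let $E_m\subset Z$ algebraize its preimage. By Lemma \ref{integral}, $\dim\fW_m<D$ and $\widehat E_m\to\fW_m$ is surjective. By induction, $\fW_m=\widehat W_m$ for a proper $A$-space $W_m$. By (F2), the $W_m$ are the infinitesimal neighbourhoods of $W_0$ in a noetherian formal algebraic space $W$, with an ideal of definition $\mathcal J$.

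The restriction of $\Bl_{\mathcal J}W$ to $W_m$ is $\operatorname{Proj}\bigoplus_i\mathcal J^i/\mathcal J^{i+m+1}$. Its $\fm$-adic completion is $\operatorname{Proj}\bigoplus_iJ^i/J^{i+m+1}=\widehat E_m$, so it equals $E_m$. Hence $Z_{/E_0}\to W$ is the blow-up of $\mathcal J$, and is a formal modification. Let $Z\to X$ be its contraction. This morphism is proper and surjective and $Z$ is proper over $A$, so $X$ is proper over $A$.

For each $n$, the morphisms $Z\otimes A_n\to X\otimes A_n$ and $Z\otimes A_n\to X_n$ are both contractions of the formal modification $Z_{/E_0}\otimes A_n\to W\otimes A_n$. Uniqueness gives compatible isomorphisms $X\otimes A_n\cong X_n$.

\emph{Step 2. Case (2).}
Apply Theorem \ref{flatten} to $\fX\to\widehat H$. We obtain a flat morphism $\fX'\to\widehat H'$, where $H'$ is proper over $A$ and $\fX'$ is an iterated blow-up of $\fX$. Its fibers have dimension $D-\dim H\leq0$, so it is finite. By (F2), $\fX'$ is algebraizable. By Step 1, so is $\fX$.

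\emph{Step 3. Case (1).}
Apply Lemma \ref{glue} to the images of the irreducible components of $Y_{\mathrm{red}}$. We may thus assume that $Y$ and $\fX$ are integral and that $\widehat Y\to\fX$ is dominant. Theorem \ref{flatten} gives an iterated blow-up $\fX'$ of $\fX$ and a closed subspace $\fY'\subset\widehat Y\times\fX'$. It is flat over $\fX'$, with fibers of dimension $e=\dim Y-D$.

This defines a morphism from $\fX'$ to the completion of the Hilbert space of $Y$, which is separated and locally of finite type over $A$ \cite[Cor.~8.2]{Hall}. Its image is $\widehat H$, with $H$ proper. Let $U\subset Y\times H$ be the universal family. Every closed point of $H$ comes from $\fX'$, so $\dim U\leq\dim H+e$. The dominant morphism $\fY'\to\widehat Y$ factors through $\widehat U$, so $U\to Y$ is surjective. Therefore
\[
D+e=\dim Y\leq\dim U\leq\dim H+e.
\]
By Step 2, $\fX'$ is algebraizable. By Step 1, so is $\fX$.
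\end{proof}

\begin{cor}\label{finite}
Fix a finite extension $A\subset A'$ of complete rings and a flat formal space $\fX$ over $A$. If $\fX_{A'}$ is algebraizable, then so is $\fX$.
\end{cor}
\begin{proof}
By flatness, $\fX_{A'}\to\fX$ is dominant. Apply Theorem \ref{moishezon}(1).
\end{proof}

\begin{cor}\label{qf}
Fix an integral formal space $\fX$ and a separated $A$-space $Y$, locally of finite type. If some morphism $\fX\to\widehat Y$ is quasi-finite at a point of $X_0$, then $\fX$ is algebraizable.
\end{cor}
\begin{proof}
Let $\widehat H$ be the image. We may take the point $x$ to be closed. Then $\widehat\Orb_{\fX,x}$ is finite over a completed local ring of $H$, so $\dim\fX\leq\dim H$ by Lemma \ref{integral}(1). Apply Theorem \ref{moishezon}(2).
\end{proof}

\begin{cor}\label{sections}
Fix a complete domain $A$ and a smooth formal space $\fX$ over $A$. Suppose that $X_0$ is connected of dimension $d$ and has a rational point. If a line bundle on $\fX$ has $d+1$ sections that are algebraically independent over $A$, then $\fX$ is algebraizable.
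\end{cor}
\begin{proof}
The completed local ring of $\fX$ at the rational point is the domain $A[[z_1,\dots,z_d]]$. So if $IJ=0$, then one of the two ideals vanishes on a dense open subset of $X_0$. That ideal is zero, because no $X_n$ has embedded points. Thus $\fX$ is integral, of dimension $\dim A+d$.

Blow up the base ideal of the sections. This gives a morphism $\fX'\to\widehat\PP^d_A$, which is dominant by algebraic independence. By Theorem \ref{moishezon}(2), $\fX'$ is algebraizable, and by Theorem \ref{moishezon}(1), so is $\fX$.
\end{proof}

\section{Effective loci}\label{s:loci}
In this section we prove Theorem \ref{B}. An algebraization along an arc provides a big line bundle over that arc. There is no reason for this line bundle to come from the base. We will move it, within its algebraic equivalence class, to one that is defined over a finite extension of the base.

\begin{lem}\label{picard}
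\begin{enumerate}
\item The N\'eron--Severi group of a smooth proper algebraic space over an algebraically closed field is finitely generated.
\item Fix a complete discrete valuation ring $V$, with fraction field $K$ and algebraically closed residue field. Let $X\to\spec V$ be smooth and proper, with connected fibers of dimension $d$.
\begin{enumerate}
\item The two fibers of $\Pic_{X/V}$ have the same dimension.
\item Some line bundle $L$ on $X$ has $d+1$ algebraically independent sections.
\item If $L'$ is algebraically equivalent to such an $L$ on the special fiber, then some power of $L'_K$ has $d+1$ sections that are algebraically independent over $K$.
\end{enumerate}
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take a normal projective Chow cover. Pullback of divisors has a left inverse, the pushforward, and both preserve algebraic equivalence. So the claim follows from the projective case \cite[XIII.5.1]{SGA6}.

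For (2a), note that the reduced identity component of the Picard scheme of a geometric fiber is an abelian variety. By (1) and Kummer theory, its dimension is half of the first $\ell$-adic Betti number, for $\ell$ invertible in $V$. That number is constant, by smooth and proper base change.

For (2b), choose a transcendence basis $f_1,\dots,f_d$ of the function field of $X_K$. Since $X$ is regular, there is an effective Cartier divisor $\Delta$ such that $1,f_1,\dots,f_d$ are sections of $\Orb(\Delta)$.

For (2c), the closure of a curve in $X_K$ is flat over $V$, and the degree of $L'\otimes L^{-1}$ on its fibers is constant. Hence $L'_K$ and $L_K$ are numerically equivalent. On a normal projective Chow cover of $X_K$, the pullback of $L_K$ is big. So the pullback of $L'_K$ is big too. Its powers have the same sections as those of $L'_K$, because $X_K$ is normal.
\end{proof}

We will reduce to the following situation.
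\begin{enumerate}
\item[$(*)$] $\fX$ is smooth over $A$. The space $X_0$ is connected of dimension $d$ and has a rational point. Every connected component of $\Pic_{X_0/k}$ is geometrically connected.
\end{enumerate}

\begin{prop}\label{key}
Assume $(*)$. There is a countable family of finite local $A$-algebras $A^i$, and line bundles $L_i$ on $\fX_{A^i}$, with the following property. Let $A\to V$ be an arc with kernel $\fp$ such that $\fX_V$ is algebraizable. Then there are an index $i$, a prime $\fq\subset A^i$ over $\fp$, and an integer $m$ such that $L_i^m$ has $d+1$ sections on $\fX_{A^i/\fq}$ that are algebraically independent over $A^i/\fq$.
\end{prop}
\begin{proof}
\emph{Construction.} The rational point lifts to a section of $\fX$. The line bundles on $X_n$ that are rigidified along this section are represented by an algebraic space $P_n$, locally of finite type over $A_n$ \cite[Thm.~7.3]{Ar69}. We have $P_n=P_{n+1}\otimes A_n$. Let $g=\dim P_0$.

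By Lemma \ref{picard}(1), the group $P_0$ has countably many connected components, and each is of finite type. Cover $P_0$ by countably many connected affine \'etale schemes $\spec C_0$. Each lifts to a system $\spec C_n\to P_n$; put $C=\varprojlim C_n$. Choose a finite homomorphism $k[y_1,\dots,y_g]\to C_0$ and lift it to
\[
\varphi\colon A\langle y\rangle=A\langle y_1,\dots,y_g\rangle\to C.
\]
By completeness $\varphi$ is finite, so $C/(y)$ is finite over $A$. The $A^i$ are the local factors of all the rings $C/(y)$, and the $L_i$ are the pullbacks of the Poincar\'e bundle.

\emph{The dimension count.} Let $\fX_V=\widehat X$, and let $K$ be the fraction field of $V$. Choose $L$ as in Lemma \ref{picard}(2b). It defines a section of $P=\Pic_{X/V}$; let $x$ be the closed point of this section. By Lemma \ref{picard}(2a), the group $P_K$ has pure dimension $g$. The point $x$ is a proper specialization of a rational point of $P_K$, so $\dim\widehat\Orb_{P,x}\geq g+1$.

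The point $x$ lifts to one of the schemes $\spec(C_0\otimes_k V/\fm_V)$. The completed base change $C_V$ of $C$ then has $\widehat\Orb_{P,x}$ among its completed local rings. So $\dim C_V\geq g+1$. But $C_V$ is finite over $V\langle y\rangle$, which is a domain of dimension $g+1$. Therefore $V\langle y\rangle\to C_V$ is injective.

It follows that every series in $\ker\varphi$ has all its coefficients in $\fp$. In particular, $\ker\varphi$ is contained in the prime $(\fp,y)$. Since $\varphi$ is finite, some prime of $C$ lies over $(\fp,y)$. This gives a local factor $A^i$ of $C/(y)$ and a prime $\fq\subset A^i$ over $\fp$.

\emph{Bigness.} Put $A'=A^i/\fq$, a finite extension of $A/\fp$. After a finite extension of $V$, we may assume that $A/\fp\subset A'\subset V$. The pullback of $L_i$ to $\fX_V$ algebraizes to a line bundle $L'$ on $X$. On the special fiber, $L$ and $L'$ are both classified by points of $\spec C_0$. So they lie over the same component of $P_0$, and this component is geometrically connected. Hence they are algebraically equivalent.

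By Lemma \ref{picard}(2c), for some $m$ the space $H^0(X_K,L'^m)$ contains $d+1$ algebraically independent sections. Then every spanning set contains $d+1$ such sections. Since $K$ is flat over $A'$, (F1) gives
\[
H^0(X_K,L'^m)=H^0(\fX_{A'},L_i^m)\otimes_{A'}K.
\]
So the sections can be chosen on $\fX_{A'}$.
\end{proof}

It remains to spread these sections out over one of countably many closed subschemes. For a line bundle $L$ on a flat formal space over $A$ and a prime $\fq\subset A$, put
\[
h(\fq,L)=\dim H^0(K^\bullet\otimes\kappa(\fq)),
\]
with $K^\bullet$ as in (F1). This is an upper semicontinuous function of $\fq$.

\begin{lem}\label{spread}
Fix a complete domain $A$, a flat formal space $\fX$ over $A$, a line bundle $L$, and a prime $\fq$ with $h(\fq,L)=h(0,L)$. If $L$ has $d+1$ sections on $\fX_{A/\fq}$ that are algebraically independent over $A/\fq$, then it has $d+1$ sections on $\fX$ that are algebraically independent over $A$.
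\end{lem}
\begin{proof}
The map $K^0\to K^1$ has constant rank over the local domain $A_\fq$. So its cokernel is free there, and its kernel commutes with reduction modulo $\fq$. After multiplication by an element outside $\fq$, the given sections therefore lift to sections $s_0,\dots,s_d$ on $\fX$.

The monomials of degree $j$ in the $s_i$ define a map $A^N\to H^0(\fX,L^j)$. By (F1), the target lies in a finite free module. The resulting matrix is injective modulo $\fq$, so it has a nonzero $N\times N$ minor. Hence it is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We first prove the following claim.
\begin{enumerate}
\item[$(\dagger)$] There is a countable set of primes $\fp_j$ such that each $\fX_{A/\fp_j}$ is algebraizable, and such that the kernel of every arc $A\to V$ with $\fX_V$ algebraizable contains some $\fp_j$.
\end{enumerate}

Let $A\to A'$ be a finite \'etale extension of complete rings. Every arc of $A$ extends to $A'$. So by Corollary \ref{finite}, if $(\dagger)$ holds for $\fX_{A'}$, then it holds for $\fX$ with the contracted primes. If $(\dagger)$ holds for two formal spaces, with primes $\fp_j$ and $\fp'_l$, then it holds for their disjoint union with the minimal primes of the ideals $\fp_j+\fp'_l$.

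After a finite separable extension of $k$, every component of $X_0$ has a rational point. After another, the Galois group acts trivially on their geometric N\'eron--Severi groups, by Lemma \ref{picard}(1). So we may assume $(*)$.

Take $(A^i,L_i)$ as in Proposition \ref{key}. For all $i$, $m$ and $r$, consider the closed set
\[
\Sigma_{i,m,r}=\{\fq\in\spec A^i : h(\fq,L_i^m)\geq r\}.
\]
These sets have countably many generic points $\fq_0$ in all. Keep those for which $\fX_{A^i/\fq_0}$ is algebraizable, and let the $\fp_j$ be their images in $\spec A$. Each $\fX_{A/\fp_j}$ is algebraizable, by Corollary \ref{finite}.

Now let $A\to V$ be an arc with kernel $\fp$ and with $\fX_V$ algebraizable. Take $i$, $\fq$ and $m$ from Proposition \ref{key}, and put $r=h(\fq,L_i^m)$. Let $\fq_0\subset\fq$ be a generic point of $\Sigma_{i,m,r}$. By semicontinuity, $h(\fq_0,L_i^m)=r$. Lemma \ref{spread} and Corollary \ref{sections} show that $\fX_{A^i/\fq_0}$ is algebraizable. So the image of $\fq_0$ is one of the $\fp_j$, and it is contained in $\fp$. This proves $(\dagger)$. Discarding the $\fp_j$ that are not minimal, we may assume that they are pairwise incomparable.

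Let $A\to B$ be given. Suppose that $\fX_B$ is algebraizable, and let $\mathfrak r\subset B$ be a prime. Applying $(\dagger)$ to an injective arc of $B/\mathfrak r$ shows that the preimage of $\mathfrak r$ contains some $\fp_j$. Conversely, suppose that this holds for each minimal prime $\mathfrak r$ of $B$. Then each $\fX_{B/\mathfrak r}$ is a base change of some $\fX_{A/\fp_j}$, so it is algebraizable. By Lemma \ref{glue}, so is $\fX_B$.

Finally, suppose that $A\to B$ is injective and $\fX_B$ is algebraizable. Every minimal prime of $A$ lies in the image of $\spec B$, so $\bigcup_jV(\fp_j)=\spec A$. Hence $\fX$ is algebraizable.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:proof}
We use the following form of Artin's criterion \cite[Cor.~4.6]{Hall}. An \'etale stack $M$ over an excellent scheme $S$ is algebraic and locally of finite presentation if it satisfies these conditions.
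\begin{enumerate}
\item[(a)] $M$ is limit preserving and $\mathbf{Aff}$-homogeneous, and its diagonal is representable.
\item[(b)] Formal objects over complete rings with residue field of finite type over $S$ are effective.
\item[(c)] The functor $\Exal_M(T,-)$ is finitely generated for every affine $M$-scheme $T$ of finite type over $S$.
\end{enumerate}

\begin{prop}\label{reduce}
Fix an excellent scheme $S$ and a moduli problem $M$ over $S$. Suppose that the underlying formal space of every formal object of $M$ over a complete ring is algebraizable. Then $M$ is an algebraic stack, locally of finite presentation over $S$.
\end{prop}
\begin{proof}
The stack $\Spc$ satisfies (a) \cite[0D1D]{Stacks}. The fibers of $M\to\Spc$ are algebraic and locally of finite presentation, so $M$ satisfies (a) as well \cite[Lem.~1.5, Lem.~3.2]{Hall}.

For (b), take a formal object over $B$. Algebraizing its underlying space gives a morphism $\spec B\to\Spc$. The formal object becomes a formal section of the algebraic stack $M\times_{\Spc}\spec B$, so it is effective.

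For (c), let $h\colon Z\to T$ be the family underlying $T\to M$. The deformations and obstructions of $\Spc$ at $T$ are given by the functors $\Ext^i(L_{Z/T},h^*(-))$ for $i=1,2$. These are coherent \cite[Thm.~C]{HallBC}. Hence $\Exal_{\Spc}(T,-)$ is finitely generated \cite[Cor.~6.8]{Hall}, say by an extension $T\subset T'$ with ideal $I$. This functor preserves direct limits \cite[Prop.~3.4]{Hall}, so we may take $I$ to be coherent.

Put $N=M\times_{\Spc}T'$. This is a locally noetherian algebraic stack, and $T$ is an $N$-scheme. By the choice of $T'$, every $M$-extension of $T$ admits a morphism of $\Spc$-extensions to $T\subset T'$. It therefore lifts to an $N$-extension. So $\Exal_N(T,-)\to\Exal_M(T,-)$ is surjective. The source is coherent \cite[Ex.~5.2]{Hall}, so the target is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Formal objects of algebraic stacks are effective, so (1) implies (2). By Lemma \ref{picard}(2b), (2) implies (3).

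Assume (3). Let $\fX$ be the formal space underlying a formal object of $M$ over a complete ring $B$. For each prime $\fp\subset B$, choose an arc $B\to V$ with kernel $\fp$. By Corollary \ref{sections}, $\fX_V$ is algebraizable. So the set $\bigcup_jV(\fp_j)$ of Theorem \ref{B} is all of $\spec B$, and $\fX$ is algebraizable. Proposition \ref{reduce} now gives (1).
\end{proof}

For general stacks, effectivity cannot be tested on arcs.

\begin{ex}\label{ex}
Fix an algebraically closed field $k$. Let $F\subset\mathbb A^2_k$ be the subsheaf of morphisms $T\to\mathbb A^2$ whose restriction to $T_{\mathrm{red}}$ lifts, \'etale locally, to the blow-up of the origin. Then $F$ is limit preserving, and the inclusion is formally \'etale. So $F$ satisfies (a) and (c). It has the same points as $\mathbb A^2$ over artinian rings and over discrete valuation rings, so it is effective on arcs. But the tautological point over $k[[x,y]]$ is not in $F$, although all of its truncations are. Hence $F$ is not algebraic.
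\end{ex}

\section{Application I: algebraization of versal deformations}\label{s:app1}
We need the approximation theorem of Conrad and de~Jong \cite{CdJ}, in the following special case of \cite[07XB]{Stacks}. Let $\Lambda$ be an excellent ring and $D$ a finite type $\Lambda$-algebra. Let $D\to B$ be a $\Lambda$-homomorphism to a complete ring whose residue field is of finite type over $\Lambda$. Then there are a finite type $D$-algebra $E$ and a maximal ideal $\mathfrak e$ such that $E/\mathfrak e^2\cong B/\fm_B^2$ as $D$-algebras and $\operatorname{gr}_{\mathfrak e}E\cong\operatorname{gr}_{\fm_B}B$.

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $S=\spec\Lambda$. Put $B=R/\fp_j$. The algebraization of $\fX_B$ descends to a smooth proper family $Z$ over a finite type subalgebra $D\subset B$. Enlarge $D$ so that it surjects onto $B/\fm_B^2$. Then the completion $\widehat D$ of $D$ at $D\cap\fm_B$ surjects onto $B$.

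The homomorphism $D\to B$ extends to the henselization of $D$, and it kills a minimal prime there. An excellent henselian local domain has integral completion \cite[IV.18.9.2]{EGA}. So after replacing $D$ by an irreducible component of an \'etale neighbourhood, we may assume that $\widehat D$ is a domain.

By versality, the projection $R\to B$ lifts to a homomorphism $R\to\widehat D$ for which $\fX_{\widehat D}$ is the completion of $Z$. Its kernel is a prime contained in $\fp_j$. By Theorem \ref{B}, this prime contains some $\fp_l$, so it equals $\fp_j$. We have thus obtained homomorphisms $B\to\widehat D\to B$ whose composition is the identity.

Choose $(E,\mathfrak e)$ as above. The composition $B\to\widehat D\to\widehat E$ is an isomorphism modulo the squares of the maximal ideals, so it is surjective. The rings $B$ and $\widehat E$ have the same Hilbert function, so it is bijective. Take $T_j=\spec E$, $t_j=\mathfrak e$ and $X_j=Z\otimes_DE$.
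\end{proof}

\section{Application II: generically finite maps and simultaneous resolutions}\label{s:app2}
Throughout this section, $S$ is an excellent scheme.

\begin{lem}\label{open}
Fix a flat proper family $Z\to T$ over a noetherian scheme, and an open subspace $Z^\circ\subset Z$. The set of $t\in T$ for which $Z^\circ$ contains all associated points of $Z_t$ is open.
\end{lem}
\begin{proof}
Let $I$ be an ideal defining $Z\setminus Z^\circ$. Call $z\in Z_t$ good if $I$ contains a nonzerodivisor of the \'etale local ring of $Z_t$ at $z$. The good points form an open set \cite[IV.11.3.7]{EGA}. The set in the lemma consists of those $t$ for which every point of $Z_t$ is good. It is open because $Z\to T$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For $Z\in\Spc(T)$, the morphisms $Z\to X_T$ and the line bundles on $Z$ form algebraic stacks, locally of finite presentation over $T$ \cite[Cor.~9.2, Thm.~8.1]{Hall}.

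In the case of $\GF_X$, let $Z^\circ$ be the quasi-finite locus of $f$. In the case of $\GP_X$, let $U\subset X_T$ be the set of points over which $L$ is ample on the fiber, and let $Z^\circ=f^{-1}(U)$. The set $U$ is open, and $L$ is relatively ample over it \cite[III.4.7.1]{EGA}. In both cases $Z^\circ$ is open and commutes with base change. By Lemma \ref{open}, $\GF_X$ and $\GP_X$ are moduli problems. So it suffices to verify the hypothesis of Proposition \ref{reduce}.

Fix a formal object over a complete ring $B$, with underlying flat formal space $\fZ$ and morphism $f\colon\fZ\to\widehat X_B$. By noetherian induction, there are ideals $I_1,\dots,I_r$ with zero product such that each $V(I_j)$ is integral. Take $r$ minimal, so that each $I_j$ has nonzero annihilator. By Lemma \ref{glue}, it suffices to algebraize each $V(I_j)$.

By flatness, $Z_n$ has the same associated points as $Z_0$, so $Z^\circ$ is schematically dense in every $Z_n$. If $V(I_j)$ did not meet $Z^\circ$, then the annihilator of $I_j$ would vanish on $Z^\circ$, and hence everywhere. So $\fY=V(I_j)$ meets $Z^\circ$. For $\GF_X$, Corollary \ref{qf} now shows that $\fY$ is algebraizable.

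For $\GP_X$, let $\widehat Y$ be the image of $\fY$, and write $g\colon\fY\to\widehat Y$. Choose a nonempty chart of $\widehat Y$ that maps into $U$. For $m\gg0$, the sections of $L^m$ over this chart generate $L^m$ and embed the special fiber \cite[III.5.2.3]{EGA}. By (F2), $g_*L^m=\widehat{\mathcal E}$ for a coherent sheaf $\mathcal E$ on $Y$. The image of $g^*\widehat{\mathcal E}\to L^m$ is $JL^m$, for an ideal $J$ that is the unit ideal over the chart.

We obtain a morphism from $\Bl_J\fY$ to the completion of $\PP(\mathcal E)$, and it is quasi-finite over the chart. By Corollary \ref{qf}, $\Bl_J\fY$ is algebraizable. By Theorem \ref{moishezon}(1), so is $\fY$.
\end{proof}

Fix a flat proper family $X\to S$ with geometrically reduced fibers. For an $S$-scheme $T$, let $\Res_{X/S}(T)$ be the set of isomorphism classes of morphisms $f\colon Z\to X_T$ such that $Z$ is smooth and proper over $T$ and each $Z_t\to X_t$ is birational.

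\begin{cor}\label{res}
The functor $\Res_{X/S}$ is an algebraic space, locally of finite presentation over $S$.
\end{cor}
\begin{proof}
For $(Z,f)\in\GF_X(T)$, let $U\subset X_T$ be the largest open subspace over which $f$ is an isomorphism. Since $Z$ and $X_T$ are flat over $T$, the formation of $U$ commutes with base change. The pair $(Z,f)$ is a simultaneous resolution exactly when $Z$ is smooth over $T$ and the subspaces $U$ and $f^{-1}(U)$ contain the associated points of all fibers. By Lemma \ref{open}, these conditions define an open substack of $\GF_X$.

An automorphism of a simultaneous resolution is the identity on the schematically dense subspace $f^{-1}(U)$. Since $Z$ is separated, it is the identity. So this open substack is an algebraic space.
\end{proof}

\end{document}
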